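# The Galois action on each cohomology group of an open Shimura variety

Claude

*Autonomous unpublished manuscript*

## Unitary groups over $\mathbb Q$

**Contents.** 0. Introduction. 1. Shimura varieties and their boundary. 2. Automorphic forms, after Franke. 3. Archimedean components of the discrete spectrum. 4. The filtration by the rank. 5. The Galois action.

# 0. Introduction

Let $Y$ be a modular curve and $Y^*$ its compactification. The Galois representations in $H^*(Y,\mathbb Q_\ell)$ can be read off the two-term complex
$$H^0(Y^*-Y)(-1)\longrightarrow H^*(Y^*).$$
Its terms are sums of pure representations. Analytically, its differential is the residue of the Eisenstein series of weight 2.

In higher rank, counting points gives only an alternating sum of cohomology groups. For intersection cohomology this is enough, because purity separates the degrees. Morel computed this sum for the groups $\mathbf{GU}(p,q)$ in [M1], and compared it with automorphic representations in [M2]. For the open variety the sum does not determine the individual groups. Harder [H] showed, already for $\mathbf{GU}(2,1)$, that the cancellations depend on central values of $L$-functions.

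The individual groups have been described in rank one, for regular coefficients ([LS]), and for some small groups such as $\mathbf{GSp}_4$ in level one ([Pe]). Franke [F2] determined the summand with the Hecke eigenvalues of the constant functions. Rohlfs–Speh [RS] and Grobner [Gr] studied residual classes of low degree. In general one has Franke's spectral sequence ([F1], 7.4). Nair [N] proposed to give it mixed structures by means of Morel's weight truncations; see also [Ni].

We construct the analogue of the two-term complex for $G=\mathbf{GU}(p,q)$, as a complex of Galois representations, for every signature, level and coefficient system.

Let $Sh$ be the tower of Shimura varieties of $G$, let $F$ be its reflex field, and let $V$ be an irreducible algebraic representation of $G$. For a standard parabolic subgroup $R=LN$, the locally symmetric space of $L$ is a product $X_{L,\ell}\times Sh_r$. The first factor belongs to a product of general linear groups, and the second is the Shimura variety of $\mathbf{GU}(p-r,q-r)$. Put
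$$\mathcal H_k=\bigoplus_{(R,W)}\operatorname{ind}_{R(\mathbb A_f)}^{G(\mathbb A_f)}\Big(\mathcal H(X_{L,\ell},W_\ell)\otimes IH(Sh_r^*,W_h)\Big)[-j].$$
Here $R$ has parabolic rank $k$, and $W=W_\ell\otimes W_h$ is a constituent of $H^j(\operatorname{Lie}N,V)$ with dominant exponent. The pairs $(R,W)$ are taken up to association, and $\mathcal H(\cdot)$ denotes square-integrable harmonic forms. The group $\operatorname{Gal}(\overline F/F)$ acts on the graded space $\mathcal H_k$ through the factors $IH$. In particular $\mathcal H_0=IH(Sh^*,V)$. Residues of Eisenstein series define a differential $d:\mathcal H_k^i\to\mathcal H_{k-1}^{i+1}$ (see 4.1).

**Theorem.** *The differential $d$ commutes with $\operatorname{Gal}(\overline F/F)$. For every $i$, the group $H^i(Sh,V)$ has a filtration stable under $G(\mathbb A_f)\times\operatorname{Gal}(\overline F/F)$, whose graded pieces are*
$$\ker\big(d:\mathcal H_k^i\to\mathcal H_{k-1}^{i+1}\big)\big/\,d\,\mathcal H_{k+1}^{i-1},\qquad 0\le k\le q.$$

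Poincaré duality gives the corresponding statement for $H^i_c$. Since this is an identity of Galois representations, no prime has to be excluded.

The proof rests on two facts.

The first is a rigidity property of the Hecke action (Theorem 5.3.1). The complex $(\mathcal H,d)$ is a functor of $R\Gamma(Sh,V)$, regarded only as an object of the derived category of smooth representations of $G(\mathbb A_f)$. In particular, the intersection cohomology of the Baily–Borel compactification can be recovered from the Hecke complex of the open variety. Every symmetry of that complex therefore acts on $(\mathcal H,d)$, and Pink's theorem identifies the action of the Galois group. The rigidity comes from a Künneth formula at infinitely many auxiliary primes. This idea is familiar from the cohomology of $S$-arithmetic groups ([BW], [BFG]).

The second fact is analytic and holds for every reductive group (Theorem 4.1.1). Franke's filtration can be reindexed by the parabolic rank, and its spectral sequence then has no differential after $d$. Local duality and cohomological induction reduce this to a statement on invariant forms, in the spirit of [F2].

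The theorem has limits. It does not determine the extensions between the graded pieces. It does not decide when a given residue vanishes, which includes the question of the vanishing of central $L$-values. It says nothing about the analytic continuation of the zeta function.

Parts 1 and 2 recall the theorems of Pink and Franke. Part 3 determines the archimedean components of the discrete representations with a given cuspidal support. Part 4 proves the degeneration. Parts 2 to 4 concern an arbitrary reductive group. Part 5 returns to unitary groups and proves the rigidity property and the main theorem.

# 1. Shimura varieties and their boundary

## 1.1. Notation

Let $G$ be a connected reductive group over $\mathbb Q$, let $K$ be a maximal compact subgroup of $G(\mathbb R)$, and let $K'\subset K$ be an open subgroup. For a rational Levi subgroup $L$, let $A_L$ be the identity component of the real points of its split centre. Put $\mathfrak a_L=\operatorname{Lie}(A_L/A_G)$, and call $\dim\mathfrak a_L$ the *rank* of $L$. We write $\mathfrak g$ for the complexified Lie algebra of $G(\mathbb R)/A_G$.

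Let $V$ be an irreducible complex algebraic representation of $G$. In analytic arguments we twist by a positive character of $G(\mathbb A)$, so that $A_G$ acts trivially.

Let $X_G$ be the tower of the spaces $G(\mathbb Q)\backslash G(\mathbb A)/A_GK'K_f$. The direct limit $R\Gamma(X_G,V)$ of their de Rham complexes is an object of the derived category $D(G)$ of smooth representations of $G(\mathbb A_f)$. The square-integrable harmonic forms are a subcomplex $\mathcal H(X_G,V)$ with zero differential. By [BG], it is the $(\mathfrak g,K')$-cohomology of the discrete spectrum.

We write $\operatorname{Ind}$ for normalized induction and $\operatorname{ind}$ for unnormalized induction. Let $R=LN$ be a rational parabolic subgroup and $W$ an irreducible constituent of $H^j(\operatorname{Lie}N,V)$. If $\mathfrak a_L$ acts on $W$ by $-\lambda-\rho_R$, we call $\lambda$ the *exponent* of $W$. "Dominant" always refers to the closed positive chamber. Restriction to the Borel–Serre face of $R$, followed by Kostant's projection, gives a morphism in $D(G)$:
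$$\operatorname{res}_{R,W}:R\Gamma(X_G,V)\longrightarrow\operatorname{ind}_{R(\mathbb A_f)}^{G(\mathbb A_f)}R\Gamma(X_L,W)[-j].$$

## 1.2. Unitary groups

Let $E$ be an imaginary quadratic field, let $n=p+q$ with $p\ge q\ge1$, and let $G=\mathbf{GU}(p,q)$ with the Shimura datum of [M1], 1.2. For the appropriate $K'$ we have $X_G=Sh(\mathbb C)$. A standard Levi subgroup of rank $k$ is
$$L=\prod_{i=1}^k\operatorname{Res}_{E/\mathbb Q}\mathbf{GL}_{n_i}\times\mathbf{GU}(p-r,q-r),\qquad r=\sum n_i .$$
Thus $X_L=X_{L,\ell}\times Sh_r(\mathbb C)$, where $Sh_r$ has dimension zero if $r=q$. Two pairs $(R,W)$ with dominant exponent are associate when they differ by a permutation of linear blocks with the same exponent.

Fix an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. Using functorial $\ell$-adic cochain complexes, we let $\operatorname{Gal}(\overline F/F)$ act on the object $R\Gamma(Sh,V)$ of $D(G)$. We let it act on
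$$R\Gamma(X_L,W)=R\Gamma(X_{L,\ell},W_\ell)\otimes R\Gamma(Sh_r,W_h)$$
through the second factor.

## 1.3. Two comparison theorems

**Theorem 1.3.1** (Pink [P], 4.2.1, 4.8 and 5.3.1; see [M1], 2.2). *The morphisms $\operatorname{res}_{R,W}$ commute with $\operatorname{Gal}(\overline F/F)$.*

For $R$ maximal, the target is a direct factor of the cohomology of the boundary strata with coefficients in $i^*Rj_*V$. The statement is then Pink's formula for this complex. His comparison morphism is a pull-back along a Hecke-equivariant tower of coverings, defined over $F$, of a formal neighbourhood of the toroidal boundary. It is therefore defined on functorial cochain complexes, and on complex points it is the topological comparison morphism. For general $R$, one composes it with a restriction that involves only the linear factor.

**Theorem 1.3.2** (Looijenga [Lo], Saper–Stern [SS]). *The complex of sheaves of $L^2$ forms on $Sh^*$ is the intersection complex.*

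Deligne's construction of the intersection complex is functorial. So the inclusion $\mathcal H(X_G,V)\to R\Gamma(Sh,V)$ is identified in $D(G)$ with the Galois-equivariant morphism $R\Gamma(Sh^*,IC_V)\to R\Gamma(Sh,V)$. The same holds for each $Sh_r$.

# 2. Automorphic forms, after Franke

In parts 2 to 4, $G$ is arbitrary.

## 2.1. Cuspidal supports

Let $\mathfrak m$ be the annihilator of $V^\vee$ in the centre $Z$ of $U(\mathfrak g)$. Let $\mathcal A$ be the space of automorphic forms on $G(\mathbb Q)A_G\backslash G(\mathbb A)$ killed by a power of $\mathfrak m$. It is the direct sum of its subspaces $\mathcal A_\varphi$ with given cuspidal support.

Fix a support $\varphi=(M,\pi)$, where the cuspidal representation $\pi$ includes its exponent. Let $\mathfrak h$ be a Cartan subalgebra of $\mathfrak g$ coming from $M$, and let $\Lambda\in\mathfrak h^*$ represent the infinitesimal character of $\pi_\infty$. It is regular and integral for $G$. This has two consequences.

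First, the stabilizer of $\pi$ in $N_G(M)(\mathbb Q)/M(\mathbb Q)$ is trivial. Second, the $\mathfrak m$-adic completion $O$ of $Z$ is the ring of formal functions on $\mathfrak h^*$ at $\Lambda$. We take $\Lambda$ as origin, so that linear forms on $\mathfrak h^*$ are elements of $O$ and act on $\mathcal A$.

For a subspace $\mathfrak b\subset\mathfrak h^*$, let $O_{\mathfrak b}$ be the ring of formal functions on $\mathfrak b$. Let $S_{\mathfrak b}$ be the module of distributions on $\mathfrak b$ supported at the origin. It is the injective hull of the residue field of $O_{\mathfrak b}$. For a rational Levi subgroup $L\supset M$ and $\mathfrak b=\mathfrak a_L^*$, we write $O_L$ and $S_L$. The group $L(\mathbb A)$ acts on both by the universal character $e^{\langle\lambda,H_L(\cdot)\rangle}$.

Put $\lambda_L=\Lambda|_{\mathfrak a_L}$, and choose a parabolic subgroup $R_L$ with Levi factor $L$ for which $\lambda_L$ is dominant. Let $\mathcal D_L$ be the space of automorphic forms on $L$ with cuspidal support $(M,\pi)$ that are square-integrable modulo $A_L$ after twisting by $e^{-\lambda_L}$. Put
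$$B_L=\operatorname{Ind}_{R_L(\mathbb A)}^{G(\mathbb A)}(\mathcal D_L\otimes S_L),\qquad\mathcal L=\{L\supset M:\mathcal D_L\ne0\}.$$

## 2.2. Franke's filtration

**Theorem 2.2.1** ([F1], Theorems 14 and 18; [FS], 1.3 and 1.4).

*(i) The map $C^*(\mathfrak g,K';\mathcal A\otimes V)\to R\Gamma(X_G,V)$ is a quasi-isomorphism.*

*(ii) $\mathcal A_\varphi$ is a quotient of $B_M$.*

*(iii) $\mathcal A_\varphi$ has a finite filtration by submodules $\mathcal A_\varphi^{\le c}$, $c\ge0$. Main values of Eisenstein series give isomorphisms*
$$\bigoplus_{L\in\mathcal L,\ |\lambda_L|=c}B_L\ \simeq\ \mathcal A_\varphi^{\le c}/\mathcal A_\varphi^{<c}.$$

Franke's graded pieces are colimits over groupoids. These become direct sums here, because the stabilizer of $\pi$ is trivial. By [BW], III.3.3 and [F1], 7.4,
$$H^*(\mathfrak g,K';B_L\otimes V)\ \text{ is the }\mathcal D_L\text{-part of }\ \operatorname{ind}\mathcal H(X_L,W)[-j],$$
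where $W\subset H^j(\operatorname{Lie}N,V)$ is the constituent that matches the infinitesimal character of $\mathcal D_L$. We say that $B_L$ *belongs to* $(R_L,W)$. The sum of these spaces over all $\varphi$ and all $L$ of rank $k$ is the space $\mathcal H_k$ of the introduction.

**Remark 2.2.2.** Let $W$ have a dominant exponent $\lambda$ of norm $c$. On $\mathcal A^{\le c}$, the morphism $\operatorname{res}_{R,W}$ factors through $\mathcal A^{\le c}/\mathcal A^{<c}$. On a summand belonging to $(R,W)$, it is induced by $\mathcal H(X_L,W)\to R\Gamma(X_L,W)$.

Indeed, $\operatorname{res}_{R,W}$ is computed by the part of the constant term along $R$ whose infinitesimal character matches $W$. The space $\mathcal A^{<c}$ is defined by requiring that the nearest dominant point to each exponent has norm $<c$. An exponent that restricts to $\lambda$ violates this. Finally, since $\Lambda$ is regular, only the identity term in the constant term of an Eisenstein series belonging to $(R,W)$ has the matching infinitesimal character.

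# 3. Archimedean components of the discrete spectrum

## 3.1. Representations of real groups

We use the Langlands classification in the form of [V], 6.5–6.6. An irreducible Harish-Chandra module with regular infinitesimal character has a parameter, defined up to conjugacy. It consists of a Cartan subgroup $H$ stable under the Cartan involution $\theta$, an element $\Lambda\in\mathfrak h^*$, and a character of $H$. Put $\nu=(\Lambda-\theta\Lambda)/2$; in this paper $\Lambda$ is always real.

The standard module is induced from a discrete series, through a parabolic subgroup for which $\nu$ is dominant. It has a unique irreducible quotient. It is generated by any one of its lowest $K$-types, and these have multiplicity one. A parameter for a Levi subgroup is also a parameter for $G$. We need three facts.

**(A)** A standard module is irreducible unless some integral root $\gamma$ satisfies $\langle\Lambda,\gamma\rangle>0>\langle\Lambda,\theta\gamma\rangle$ ([SV], 6.19).

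Let $R=LN$ with $H\subset L$. Changing parabolic subgroups one wall at a time gives two consequences. If no such $\gamma$ occurs in the opposite of $N$, then $\operatorname{Ind}_R$ carries the standard module of $L$ to that of $G$. If no root outside $L$ is integral, then $\operatorname{Ind}_R$ carries the irreducible module to the irreducible module with the same parameter.

**(B)** Cohomological induction in the good range is concentrated in one degree, exact and faithful. It carries standard modules to standard modules and irreducible modules to irreducible modules, with the usual shift of parameters ([KV], chapters VIII and XI; [V], 8.2.4).

A simple root lies in the $\tau$-invariant exactly when it is compact imaginary, or complex with $\theta\gamma<0$, or real and satisfies the parity condition ([V], 8.5.18). These conditions are unchanged by real or cohomological induction.

**(C)** An irreducible unitary module with regular integral infinitesimal character is a sum of modules $A_{\mathfrak q}(\lambda)$ on the identity component ([SR]). The parameter of $A_{\mathfrak q}(\lambda)$ comes, as in (B), from that of a character of the Levi factor of $\mathfrak q$ ([VZ], 6.16).

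## 3.2. The parameter of a discrete representation

Take $(H,\Lambda)$ from the parameter of $\pi_\infty$. Positive and simple roots are those defined by $\Lambda$. For $L\supset M$, let $\Delta_L$ be its set of roots, and let $J_L$ be the irreducible $L(\mathbb R)$-module with this parameter. Put
$$\Psi=\{\gamma>0:\ \theta\gamma<0\}.$$
For a set $I$ of simple roots, let $\Delta_I$ be the root system it generates, $\rho_I$ the half-sum of its positive roots, and $\langle I\rangle$ its linear span.

**Definition 3.2.1.** A set $I\subset\Delta_L$ of simple roots is *adapted* to $L$ if:

- (a) every $\gamma\in I$ satisfies $\langle\Lambda,\gamma^\vee\rangle=1$ and lies in the $\tau$-invariant;
- (b) $\Delta_I$ is stable under $\theta$;
- (c) $\Lambda-\rho_I-\lambda_L$ is fixed by $\theta$.

Suppose that $J_L\otimes e^{-\lambda_L}$ is unitary. By (C), the simple roots of the Levi factor of $\mathfrak q$ form an adapted set. They are simple for $G$ because $\langle\Lambda,\gamma^\vee\rangle=1$. We remove the components that consist of imaginary roots, and call the remaining adapted set $I_L$.

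**Lemma 3.2.2.** *Let $I$ be adapted to $L$.*

*(i) The imaginary roots of $\Delta_I$ lie in the span of its imaginary simple roots. The other positive roots of $\Delta_I$ form the set $\Psi\cap\Delta_L$.*

*(ii) Induction from $R_L$ carries the standard module of $L$ to that of $G$.*

*(iii) $\nu-\lambda_L\in\langle I\rangle$.*

*Proof.* By (a), $\nu$ vanishes on the imaginary roots of $I$ and is positive on the others. A positive root $\gamma\in\Delta_I$ with $\langle\nu,\gamma\rangle=0$ is therefore a sum of imaginary simple roots. If $\langle\nu,\gamma\rangle>0$, then $\theta\gamma\in\Delta_I$ pairs negatively with $\nu$, so $\gamma\in\Psi$.

Put $\mu=\Lambda-\rho_I=(\Lambda+w_I\Lambda)/2$, where $w_I$ is the longest element of the Weyl group of $I$. This vector is orthogonal to $I$ and positive on the positive roots outside $\Delta_I$. By (c), $\theta\mu=\mu-2\lambda_L$. For $\gamma\in\Psi-\Delta_I$ we obtain
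$$\langle\mu,\gamma\rangle>0>\langle\mu,\theta\gamma\rangle=\langle\mu,\gamma\rangle-2\langle\lambda_L,\gamma\rangle .$$
Hence $\langle\lambda_L,\gamma\rangle>0$, and $\gamma$ occurs in the radical of $R_L$. This finishes (i), and gives (ii) by (A). Finally $2(\nu-\lambda_L)=\rho_I-\theta\rho_I$, which gives (iii). $\square$

Suppose that $L\subset L'$ and that $I_L$ and $I_{L'}$ are both defined. By (i), the highest root of each component of $I_L$ lies in $\Psi\cap\Delta_{L'}$. Hence $I_L\subset I_{L'}$.

**Proposition 3.2.3.** *Let $L\in\mathcal L$. As a Harish-Chandra module, $\mathcal D_L$ is a direct sum of copies of $J_L$. Moreover $(\mathfrak a_M^L)^*\subset\langle I_L\rangle$.*

*Proof.* This is clear for $L=M$. By induction we may assume that $L=G\ne M$, and that the result holds for smaller Levi subgroups.

Let $J$ be an irreducible $(\mathfrak g,K)$-summand of $\mathcal D_G$. By 2.2.1 (iii), it is a direct summand of $\mathcal A_\varphi^{\le0}$. The projection onto $J$ does not extend to $\mathcal A_\varphi$. Indeed, $\mathfrak mJ=0$, whereas $\mathfrak m\mathcal A_\varphi=\mathcal A_\varphi$ by 2.2.1 (ii).

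If we try to extend the projection one step at a time, we therefore meet a non-split extension of some $B_L$ by $J$, with $\lambda_L\neq0$. By Lemma 4.3.1 below, $L$ has rank one and $J$ is a quotient of $\operatorname{Ind}_{R_L}J_L$. Lemma 3.2.2 (ii) gives $J=J_G$, so $I_G$ is defined. The line $\mathfrak a_L^*$ is spanned by
$$\lambda_L=\nu-(\nu-\lambda_L)\in\langle I_G\rangle,$$
and $(\mathfrak a_M^L)^*\subset\langle I_L\rangle\subset\langle I_G\rangle$. $\square$

Let $\operatorname{pr}$ be the orthogonal projection onto $\mathfrak a_M^*$. The proposition gives $(\mathfrak a_M^L)^*=\operatorname{pr}\langle I_L\rangle$. Hence, for $L,L'\in\mathcal L$,
$$I_L\subset\Delta_{L'}\ \Longrightarrow\ L\subset L'.\tag{1}$$

## 3.3. A common model for the induced families

Put $I=\bigcup_{L\in\mathcal L}I_L$, and let $G_1$ be the smallest rational Levi subgroup containing every $L\in\mathcal L$. Then $\operatorname{pr}\langle I\rangle=(\mathfrak a_M^{G_1})^*\subset\langle I\rangle$.

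The set $I$ is adapted to $G_1$. Conditions (a) and (b) are clear. For (c), note that $\mu=\Lambda-\rho_I$ is the projection of $\Lambda$ on $\langle I\rangle^\perp$. So $(\mu-\theta\mu)/2$ is the projection of $\nu$. This is $\lambda_{G_1}$, because $\nu-\lambda_M$ and $\lambda_M-\lambda_{G_1}$ lie in $\langle I\rangle$.

The vector $\mu-\lambda_{G_1}$ thus defines a $\theta$-stable parabolic subalgebra $\mathfrak q$ of $\mathfrak g_1$, for which $\Lambda$ is in the good range. Its Levi factor $U\subset G_1(\mathbb R)$ contains $H$ and has root system $\Delta_I$. Let $\mathfrak u$ be its Lie algebra and $K_U=K\cap U$. Define $\mathcal R$ to be cohomological induction from $\mathfrak q$, followed by $\operatorname{Ind}_{R_{G_1}}$.

By (B), the irreducible $U$-module with our parameter has full $\tau$-invariant, so it is finite-dimensional. By (a), the derived algebra acts trivially on it. By 3.2.2 (i), $H$ is maximally split in $U$, so it meets every component of $U$. The module is therefore a character $\xi$.

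Let $L\in\mathcal L$. By 3.2.2 (i), the root system of $U\cap L$ is generated by $I_L$ and the imaginary roots of $I$. So $U\cap L$ is the Levi factor of a standard real parabolic subgroup $P_L$ of $U$. Put
$$Y_L=\operatorname{Ind}_{P_L}^U(\xi e^{\rho_{P_L}}\otimes O_L),\qquad T_L=\operatorname{Ind}_{R_L(\mathbb R)}^{G(\mathbb R)}(J_L\otimes O_L).$$
The special fibre of $Y_L$ is the space of densities on $P_L\backslash U$, twisted by $\xi$. For $L\subset L'$ in $\mathcal L$, integration along the fibres and the restriction $O_L\to O_{L'}$ give surjections $p_{L,L'}:Y_L\to Y_{L'}$. They are transitive.

**Proposition 3.3.1.** *Let $L,L'\in\mathcal L$.*

*(i) $\mathcal R(Y_L)\simeq T_L$.*

*(ii) If $L\subset L'$, then $\operatorname{Hom}_{\mathfrak g,K}(T_L,T_{L'})$ is free over $O_{L'}$, with basis $\mathcal R(p_{L,L'})$.*

*(iii) Let $\mathfrak b$ be a subspace of $\mathfrak a_L^*\cap\mathfrak a_{L'}^*$. If there is a non-zero morphism $T_L\otimes O_{\mathfrak b}\to T_{L'}\otimes O_{\mathfrak b}$, then $L\subset L'$.*

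*Proof.* Both modules in (i) are completions of algebraic families over the local ring of $\mathfrak a_L^*$ at $0$. Their $K$-isotypic parts are free of finite rank, and their formation commutes with specialization. For cohomological induction, this holds because each $K$-isotypic part is computed by a finite complex of finite free modules, whose special fibre has cohomology in a single degree.

By (B) and 3.2.2 (ii), both special fibres are non-zero quotients of the standard module of $G$. Fix a lowest $K$-type $\tau$. It occurs with rank one in each family, and generates it by Nakayama's lemma. So both families are torsion-free quotients of the constant family $U(\mathfrak g)\otimes_{U(\mathfrak k)}\tau$. The two kernels are determined by the fibres at a Zariski dense set of points.

For generic small real $\lambda\in\mathfrak a_L^*$, no root outside $L$ is integral for $\Lambda+\lambda$. By (A) and (B), both fibres at $\lambda$ are then the irreducible module whose parameter is that of $J_L\otimes e^\lambda$. This proves (i).

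A morphism is $O$-linear and is determined by its effect on $\tau$. Since $\mathcal R(p_{L,L'})$ is surjective, (ii) follows.

Let $u$ be as in (iii). Over $O_{\mathfrak b}$ we have $u\circ\mathcal R(p_{M,L})=c\,\mathcal R(p_{M,L'})$ for some $c\ne0$. The target is torsion-free, so $\mathcal R(p_{M,L'})$ factors through $\mathcal R(p_{M,L})$. Reduce modulo $\mathfrak m$. Since $\mathcal R$ is exact and faithful, $p_{M,L'}$ factors through $p_{M,L}$ on the special fibres. Dually, every function on $P_{L'}\backslash U$ is left invariant under $P_L$. So $P_L\subset P_{L'}$, and (1) gives $L\subset L'$. $\square$

**Lemma 3.3.2.** *There are an integer $e$ and a finite-dimensional $U$-module $V'$, with $\xi\otimes V'$ trivial on $U^0$, that have the following property. For $Y$ a direct sum of modules $Y_L$, the complexes*
$$C^*(\mathfrak g,K';\mathcal R(Y)\otimes V)\quad\text{and}\quad C^*(\mathfrak u,K_U;Y\otimes V')[-e]$$
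*are joined by a chain of quasi-isomorphisms that is natural in $Y$.*

*Proof.* Replace $K'$ by $K$ and $V$ by $V\otimes\mathbb C[K/K']$. Apply Shapiro's lemma to $\operatorname{Ind}_{R_{G_1}}$. Then apply it to the Zuckerman functor and to production from $\mathfrak q$, using the functorial standard resolutions ([KV], chapters III and V).

Each step replaces the coefficients by the cochain complex of a nilradical. This is a finite-dimensional complex of semisimple modules over the Levi factor, so we may replace it by its cohomology. By Kostant's theorem and Wigner's lemma, only the component with infinitesimal character opposite to that of $\xi$ contributes. $\square$

# 4. The filtration by the rank

## 4.1. Statement

**Theorem 4.1.1.** *(i) $\mathcal A_\varphi$ has an increasing filtration by $(\mathfrak g,K)\times G(\mathbb A_f)$-submodules $F_k$, with*
$$F_k/F_{k-1}=\bigoplus_{\operatorname{rank}L=k}B_L.$$

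*(ii) Let $L$ have rank $k$, let $f\in\operatorname{Ind}_{R_L}\mathcal D_L$, and let $\sum_jE_j(f)t^j$ be the expansion of its Eisenstein series along a generic line through $\lambda_L$. Then $E_0(f)\in F_k$ and $E_{-1}(f)\in F_{k-1}$. The class of $E_{-1}(f)$ modulo $F_{k-2}$ is a sum of elements*
$$\rho_{L,L'}(f)\in\operatorname{Ind}_{R_{L'}}\mathcal D_{L'}\subset B_{L'},$$
*over the $L'\supset L$ of rank $k-1$.*

*(iii) The spectral sequence of the filtration $F$, which converges to $H^*(\mathfrak g,K';\mathcal A_\varphi\otimes V)$, degenerates at $E_2$.*

Summing over $\varphi$, we denote by $d:\mathcal H_k\to\mathcal H_{k-1}[1]$ the first differential of this spectral sequence.

The proof also computes $d$. Up to a shift and reversal of degrees, the cohomology of $B_L$ is $\Omega_L\otimes\operatorname{Ind}\mathcal D_{L,f}$. Here $\mathcal D_L=J_L\otimes\mathcal D_{L,f}$, and $\Omega_L$ is the homology of the compact dual of $(U\cap L)/A_L$, twisted by a representation of a finite group. The component of $d$ from $L$ to $L'$ is the tensor product of the direct image $\Omega_L\to\Omega_{L'}$ with the finite part of $\rho_{L,L'}$. This holds up to a non-zero constant that depends on the normalizations.

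## 4.2. Proof of the theorem

As a $(\mathfrak g,K)$-module, $B_L$ is a direct sum of copies of $T_L\otimes_{O_L}S_L$.

*Proof of (i).* Suppose that $L,L'\in\mathcal L$ are incomparable for inclusion. We claim that every extension of $B_L$ by $B_{L'}$ that is a subquotient of $\mathcal A_\varphi$ splits uniquely. If it did not split, Lemma 4.3.1 would give a non-zero morphism $T_L\otimes S_{\mathfrak b}\to T_{L'}\otimes S_{\mathfrak b}$, with $\mathfrak b=\mathfrak a_L^*\cap\mathfrak a_{L'}^*$. Applying $\operatorname{Hom}_O(S_{\mathfrak b},\cdot)$ would contradict 3.3.1 (iii). The splitting is unique by the same lemma, so it commutes with $G(\mathbb A_f)$.

If $L\subset L'$, then $|\lambda_{L'}|\le|\lambda_L|$. So Franke's filtration has a refinement with one piece at each step, in which $B_{L'}$ comes before $B_L$ whenever $L\subsetneq L'$. Any two such orderings differ by exchanges of consecutive incomparable terms. By the claim, every such ordering is realized by a filtration. Order the pieces by rank. Pieces of equal rank are incomparable, so they form a direct sum.

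*Proof of (ii).* The same argument gives a submodule $\mathcal A_{\supset L}\subset F_k$ whose pieces are the $B_{L'}$ with $L'\supset L$. Suppose that some $E_j$ is non-zero modulo this submodule, and take $j$ minimal. Then $E_j$ is a $(\mathfrak g,K)$-morphism from $\operatorname{Ind}\mathcal D_L$ to $\mathcal A_\varphi/\mathcal A_{\supset L}$. It yields a non-zero morphism to some $\operatorname{Ind}\mathcal D_{L'}$ with $L\not\subset L'$. This contradicts 3.3.1 (iii) for $\mathfrak b=0$. So every $E_j(f)$ lies in $\mathcal A_{\supset L}$.

Let $\eta$ be the direction of the line. For a linear form $x$ we have $xE_j=x(\eta)E_{j-1}$. The class of $E_0(f)$ in $B_L$ is $f$, which is killed by $\mathfrak m$. So $E_{-1}(f)\in F_{k-1}$.

The $L'$-component of $E_{-1}(f)$ is killed by the forms that vanish on $\eta$, and by those that vanish on $\mathfrak a_{L'}^*$. Hence it is killed by $\mathfrak m$, which proves (ii).

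We record the description of $\rho_{L,L'}$ that this gives. Choose $x$ vanishing on $\mathfrak a_{L'}^*$ with $x(\eta)=1$. Then $\rho_{L,L'}(f)$ is obtained by lifting $f$ to the extension of $B_L$ by $B_{L'}$ and multiplying by $x$.

*Proof of (iii).* We may take invariants under a compact open subgroup of $G(\mathbb A_f)$; we omit this from the notation.

**Step 1: local duality.** Let $B\mapsto\widehat B$ be derived $\mathfrak m$-adic completion. Compute it as $\operatorname{Hom}_Z$ from the telescope complex, a bounded complex of free $Z$-modules. Applied to each $K$-isotypic part, it is an exact functor from $(\mathfrak g,K)$-modules to complexes of such modules. It commutes with $C^*(\mathfrak g,K';\,\cdot\otimes V)$.

By Wigner's lemma, $\mathfrak m$ kills $H^*(\mathfrak g,K';B\otimes V)$. So the cochain complex is already derived complete, and $B\to\widehat B$ induces an isomorphism on $(\mathfrak g,K')$-cohomology. We may therefore replace the filtered module $\mathcal A_\varphi$ by the filtered complex $\widehat{\mathcal A}_\varphi$.

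Let $L$ have rank $k$. The local cohomology of $O_L$ is $S_L[-k]$, so $\widehat S_L\simeq O_L[k]$. Therefore
$$\widehat B_L\simeq(T_L\otimes_{O_L}Q_L)[k],\qquad Q_L=\operatorname{Ind}(\mathcal D_{L,f}\otimes O_L),$$
and $Q_L$ is free of finite rank over $O_L$.

Thus the $k$-th graded piece of $\widehat{\mathcal A}_\varphi$ has cohomology only in degree $-k$. By [BBD], 3.1.8, $\widehat{\mathcal A}_\varphi$ is filtered quasi-isomorphic to an ordinary complex with its stupid filtration:
$$T^\bullet,\qquad T^{-k}=\bigoplus_{\operatorname{rank}L=k}T_L\otimes_{O_L}Q_L .$$
The component of its differential from $L$ to $L'$ vanishes unless $L\subset L'$, because otherwise the extension splits. For $L\subset L'$, by 3.3.1 (ii), this component is $\mathcal R(p_{L,L'})\otimes r_{L,L'}$ for a unique $O$-linear map $r_{L,L'}:Q_L\to Q_{L'}$.

Completion commutes with the Koszul complex of $x$. So the reduction of this component modulo $\mathfrak m$ is the operation of lifting and multiplying by $x$, which is $\rho_{L,L'}$.

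By 3.3.1 (ii) again, the maps $p_{L,L'}\otimes r_{L,L'}$ define a complex $Y^\bullet$ with terms $\bigoplus Y_L\otimes Q_L$, and $T^\bullet=\mathcal R(Y^\bullet)$. By Lemma 3.3.2, it remains to study the double complex $C^*(\mathfrak u,K_U;Y^\bullet\otimes V')$.

**Step 2: invariant forms.** Let $\mathfrak u_L=\mathfrak k_L\oplus\mathfrak s_L$ be the Cartan decomposition of the Lie algebra of $U\cap L$, and put $K_L=K_U\cap L$. Let $\varepsilon$ be the tensor product of $\xi\otimes V'$ with the orientation character of $U$. It is a representation of $\pi_0(U)$.

Poincaré duality and Shapiro's lemma for densities identify the column indexed by $L$ with the chain complex
$$C_*(\operatorname{Lie}P_L,K_L;Q_L\otimes\varepsilon).$$
The change of degrees is the same for every $L$. The horizontal maps are induced by the inclusions $P_L\subset P_{L'}$ and by the maps $r_{L,L'}$.

Inside this double complex lies the double complex with columns $C_*(\mathfrak u_L,K_L;Q_L\otimes\varepsilon)$. The inclusion is a quasi-isomorphism on each column. Indeed, take a central element of $\mathfrak u_L$ that is positive on the nilradical. It acts on $Q_L$ through $\mathfrak m$, so it acts invertibly on the quotient complex.

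Write $\mathfrak u_L=\mathfrak u_L^1\oplus\mathfrak a_L$, where $\mathfrak u_L^1$ is the kernel of $H_L$. The column becomes $\Omega_L\otimes\operatorname{Kos}(\mathfrak a_L;Q_L)$, where
$$\Omega_L=\Big({\textstyle\bigwedge}^*(\mathfrak s_L/\mathfrak a_L)\otimes\varepsilon\Big)_{K_L}$$
has zero differential. A basis of $\mathfrak a_L$ acts on $Q_L$ as a regular system of parameters of $O_L$. So the projection
$$C_*(\mathfrak u_L,K_L;Q_L\otimes\varepsilon)\longrightarrow\Omega_L\otimes Q_L/\mathfrak mQ_L\tag{2}$$
is a quasi-isomorphism.

We claim that the horizontal maps preserve the kernels of the maps (2). This is clear for chains with coefficients in $\mathfrak mQ_L$, and for chains divisible by an element of $\mathfrak a_{L'}$. There remain the chains divisible by an element $a\in\mathfrak a_L^{L'}$. By Proposition 3.2.3, $a$ lies in the derived algebra of $\mathfrak u_{L'}$. Lemma 4.3.2 then shows that such a chain has zero image in $\Omega_{L'}$.

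The maps (2) therefore form a morphism of double complexes. It is a quasi-isomorphism on each column, and its target has zero vertical differential. This proves (iii), together with the description of $d$ in 4.1. $\square$

## 4.3. Two technical lemmas

For an $O$-module $B$ and a subspace $\mathfrak b\subset\mathfrak h^*$, let $B[\mathfrak b]$ be the submodule killed by the linear forms that vanish on $\mathfrak b$.

**Lemma 4.3.1.** *Let $0\to B'\to X\to B_L\to0$ be an exact sequence of $(\mathfrak g,K)$-modules on which $\mathfrak m$ is locally nilpotent. Suppose that $B'=B'[\mathfrak b']$ for a subspace $\mathfrak b'\not\supset\mathfrak a_L^*$, and put $\mathfrak b=\mathfrak b'\cap\mathfrak a_L^*$. The sequence has at most one splitting. If it has none, then $\mathfrak b$ is a hyperplane of $\mathfrak a_L^*$, and there is a non-zero morphism $B_L[\mathfrak b]\to B'$.*

*Proof.* Choose a linear form $x$ that vanishes on $\mathfrak b'$ but not on $\mathfrak a_L^*$. It is surjective on $B_L$ and zero on $B'$. So $\operatorname{Hom}(B_L,B')=0$, which gives uniqueness.

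Lifting to $X$ and multiplying by $x$ defines a morphism $\delta:\ker(x|B_L)\to B'$. If $\delta=0$, then $xX$ is a complement to $B'$. If $\mathfrak b$ is a hyperplane, the source of $\delta$ is $B_L[\mathfrak b]$. If $\mathfrak b$ has larger codimension, a second form that vanishes on $\mathfrak b'$ is surjective on the source of $\delta$, so $\delta=0$. $\square$

**Lemma 4.3.2.** *Let $\omega$ be an invariant form on the symmetric space of a real reductive algebraic group with Lie algebra $\mathfrak l=\mathfrak k\oplus\mathfrak s$. Let $a\in\mathfrak s\cap[\mathfrak l,\mathfrak l]$. Then $\omega(a,y_2,\dots,y_m)=0$ whenever the elements $y_i\in\mathfrak s$ commute with $a$.*

*Proof.* Regard $\omega$ as a closed invariant form on the compact dual. For $y\in\mathfrak l_{\mathbb C}$, the contraction $\iota_y\omega$ with the corresponding vector field is closed. The map $y\mapsto[\iota_y\omega]$ is equivariant, with values in a trivial representation. So it vanishes on the derived algebra, and $\iota_a\omega$ is exact.

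Restrict $\iota_a\omega$ to the compact dual of the centralizer of $a$. The result is an exact invariant form on a compact symmetric space. Hence it is zero. $\square$

# 5. The Galois action

From now on $G=\mathbf{GU}(p,q)$.

## 5.1. Segments and links

Let $R$ be a standard parabolic subgroup. Let $D=D_1\otimes\dots\otimes D_k\otimes D_0$ be an irreducible discrete automorphic representation of its Levi factor, up to twist, such that $\operatorname{Ind}_RD_\infty$ has the infinitesimal character of $V^\vee$. Put $I(R,D)=\operatorname{Ind}_RD_f$. We call $(R,D)$ *dominant* if the exponent of $D$ is dominant. Each $\mathcal H_k^i$ is an admissible direct sum of representations $I(R,D)$, with $(R,D)$ dominant of rank $k$.

A *segment* is a set $\{\Pi,\Pi|\cdot|,\dots,\Pi|\cdot|^m\}$, where $\Pi$ is a cuspidal representation of a general linear group over $E$. Its *centre* is the average of the real exponents of its members.

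By [MW], each $D_i$ with $i\ge1$ is attached to a segment. By [Sh], Theorem A.1 (see also [M2], 8.5), the base change of $D_0$ is an isobaric sum of conjugate self-dual discrete representations with the expected infinitesimal character. These are attached to segments of centre $0$. We obtain a sequence of blocks:
$$D_1,\ \dots,\ D_k,\quad\text{the segments of }D_0,\quad D_k^{c\vee},\ \dots,\ D_1^{c\vee}.$$
The pair $(R,D)$ is dominant exactly when the centres are weakly decreasing along this sequence.

Let $\Sigma$ be the union of all these segments. Since the infinitesimal character is regular, the members of $\Sigma$ have pairwise disjoint sets of exponents at infinity. In particular they are distinct. A *link* is a pair $(\Pi,\Pi|\cdot|)$ contained in one segment. The *type* $\psi$ of $(R,D)$ consists of $\Sigma$ and the set of links. We write $\psi\le\psi'$ if $\Sigma=\Sigma'$ and every link of $\psi$ is a link of $\psi'$.

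The rank $k$ is half the number of segments that are not conjugate self-dual. A segment that is a union of several disjoint segments contains at most one conjugate self-dual one among them. If it contains one, it is itself conjugate self-dual. So $k$ is a strictly decreasing function of $\psi$. So is the norm of the exponent, because joining segments replaces distinct centres by their weighted mean.

## 5.2. Vanishing of extensions

**Proposition 5.2.1.** *Suppose that $R\operatorname{Hom}_{D(G)}\big(I(R,D),I(R',D')\big)\ne0$. Then $\Sigma=\Sigma'$. Moreover, if $(\Pi,\Pi|\cdot|)$ is a link of $(R,D)$, then in the sequence of $(R',D')$ the block of $\Pi|\cdot|$ does not come strictly before the block of $\Pi$.*

*Proof.* Write $I=\bigotimes_vI_v$ and $I'=\bigotimes_vI'_v$ for the two representations.

We first show that $\operatorname{Hom}(I_v,I'_v)\ne0$ for almost all $v$. Let $S$ be a finite set of primes at which this group vanishes. Each $I_v$ has finite length, so it has a resolution by finitely generated projective representations. The Künneth formula gives
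$$R\operatorname{Hom}(I,I')=\bigotimes_{v\in S}R\operatorname{Hom}(I_v,I'_v)\otimes R\operatorname{Hom}(I^S,I'^S).$$
The right side has no cohomology in degrees $<|S|$. So $S$ cannot be arbitrarily large.

Let $v$ be a prime split in $E$, let $w$ be a place above $v$, and assume that all data are unramified at $v$. Then $G(\mathbb Q_v)=\mathbf{GL}_n(E_w)\times\mathbb Q_v^\times$. On the first factor, $I_v$ is induced from the local components of its blocks, in the order given in 5.1. A non-zero morphism $I_v\to I'_v$ forces the two multisets of $n$ Satake characters to agree.

By [HLTT], there is a semisimple Galois representation $r_\Sigma$ attached to $\Sigma$. The Chebotarev theorem gives $r_\Sigma\simeq r_{\Sigma'}$, and then [JS] gives $\Sigma=\Sigma'$.

By [AHTW], the Hodge–Tate weights of $r_\Sigma$ are given by the infinitesimal character, so they are distinct. By Sen's theorem, some element of the image of $r_\Sigma$ has distinct eigenvalues. This is an open condition. So we may choose $w$ such that the $n$ Satake characters are pairwise distinct and $\operatorname{Hom}(I_v,I'_v)\ne0$. Each of these characters then belongs to a unique member of $\Sigma$.

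The representation $I'_v$ embeds in a principal series $\chi_1\times\dots\times\chi_n$ that lists the characters block by block. By Frobenius reciprocity, $(\chi_1,\dots,\chi_n)$ occurs in the Jacquet module of $I_v$.

On the other hand, $I_v$ is a subquotient of a representation induced from characters of general linear groups. There is one such character for each string $\chi,\chi|\cdot|,\dots,\chi|\cdot|^m$ in a segment. Its Jacquet module is that string, in that order. By the geometric lemma, every ordering that occurs in the Jacquet module of $I_v$ is a shuffle of these strings.

Thus, if $\chi$ belongs to $\Pi$ and $(\Pi,\Pi|\cdot|)$ is a link of $(R,D)$, then $\chi$ comes before $\chi|\cdot|$ in $(\chi_1,\dots,\chi_n)$. This is the assertion. $\square$

**Corollary 5.2.2.** *Let $(R,D)$ have type $\psi$.*

*(i) If $(R',D')$ is dominant of type $\psi'$ and $\psi\not\le\psi'$, then $R\operatorname{Hom}(I(R,D),I(R',D'))=0$.*

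*(ii) Let $(R_0,D^0)$ have type $\psi_0\le\psi$, and let $L_0$ be the Levi factor of $R_0$. Let $R'\subsetneq R_0$. Suppose that $D'$ is dominant relative to $L_0$, and that it induces to $L_0$ with the infinitesimal character of $D^0$. Then $R\operatorname{Hom}(I(R,D),I(R',D'))=0$.*

*Proof.* We may assume that $\Sigma=\Sigma'$. Suppose that $(\Pi,\Pi|\cdot|)$ is not a link of $(R',D')$. Then $\Pi$ ends one segment and $\Pi|\cdot|$ begins another, whose centre is strictly larger. In a dominant order the second segment comes first. Proposition 5.2.1 now gives (i).

In (ii), the infinitesimal character determines how $\Sigma$ is distributed among the blocks of $L_0$. So the distribution is the same for $D'$ and for $D^0$. Each link of $\psi_0$ has both ends in one such block, and the order of $D'$ is dominant inside that block.

If $R\operatorname{Hom}$ were non-zero, every link of $\psi_0$ would therefore be a link of $(R',D')$. This would give $\operatorname{rank}R'\le\operatorname{rank}R_0$, a contradiction. $\square$

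These statements extend to admissible direct sums. Indeed, such a sum is also a product in the category of smooth representations, and products are exact there.

## 5.3. Rigidity of the filtration

Let $\mathcal T_\psi\subset D(G)$ be the triangulated subcategory generated by the admissible direct sums of the $I(R,D)$ with $(R,D)$ dominant of type $\psi$. Define $\mathcal T_k$ in the same way, using the dominant pairs of rank $k$.

**Theorem 5.3.1.** *We have $R\operatorname{Hom}(\mathcal T_k,\mathcal T_{k'})=0$ for $k<k'$. The object $R\Gamma(Sh,V)$ of $D(G)$ has a unique filtration whose $k$-th graded piece lies in $\mathcal T_k$. Its first step is $R\Gamma(Sh^*,IC_V)$, and the first page of its spectral sequence is $(\mathcal H,d)$. Every endomorphism of $R\Gamma(Sh,V)$ in $D(G)$ acts on this spectral sequence.*

*Proof.* The vanishing follows from 5.2.2 (i), since the rank decreases with $\psi$. Theorem 4.1.1 (i) provides the filtration, and Theorem 1.3.2 identifies its first step. By the vanishing and [BBD], 1.1.9, an endomorphism extends uniquely to each triangle of the filtration. Uniqueness of the filtration follows in the same way. $\square$

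In particular, $\operatorname{Gal}(\overline F/F)$ acts on $\mathcal H$ and commutes with $d$. We must check that this is the action described in the introduction.

**Proposition 5.3.2.** *The two actions of $\operatorname{Gal}(\overline F/F)$ on $\mathcal H$ agree.*

*Proof.* By 5.2.1, the decomposition of $R\Gamma(Sh,V)$ according to $\Sigma$ is canonical. Fix $\Sigma$, so that only finitely many types occur.

By 5.2.2 (i) and the octahedral axiom, each set of types that is closed upwards defines a canonical triangle. Its first term is built from the pieces whose types lie in the set, and its third term from the other pieces. Franke's steps $\mathcal A^{\le c}$ are of this form.

Fix a type $\psi$. Let $a:X\to R\Gamma(Sh,V)$ be the first term for the set $\{\psi'\ge\psi\}$. There is a canonical triangle
$$X'\longrightarrow X\overset{b}{\longrightarrow}\operatorname{gr}_\psi\overset{+1}{\longrightarrow},$$
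in which $X'$ is built from types $\psi'>\psi$. The maps $a$ and $b$ commute with the Galois group.

All pieces of type $\psi$ belong to one pair $(R,W)$, up to association. Let
$$i:H\longrightarrow C$$
be the $\Sigma$-part of $\operatorname{ind}\mathcal H(X_L,W)[-j]\to\operatorname{ind}R\Gamma(X_L,W)[-j]$. By 1.3.2, $i$ is equivariant for the actions through $Sh_r$.

Every summand of $H$ has type $\psi$. Indeed, $W$ determines the blocks, and a set without repetitions has at most one partition into segments of centre $0$. Let $e:\operatorname{gr}_\psi\simeq H$ be Franke's identification. Let $c$ be the norm of the exponent of $\psi$. Then $a$ factors through $\mathcal A^{\le c}$, and Remark 2.2.2 gives
$$\operatorname{res}_{R,W}\circ\,a=i\circ e\circ b .$$

Let $\sigma\in\operatorname{Gal}(\overline F/F)$, and put $u=e\sigma-\sigma e$. By Theorem 1.3.1, we have $i\circ u\circ b=0$.

Apply Theorem 4.1.1 (i) to $L$. It shows that the cone of $i$ is built from representations $I(R',D')$ of the kind considered in 5.2.2 (ii). So $R\operatorname{Hom}(X,\operatorname{Cone}(i))=0$, and $u\circ b=0$.

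Finally $R\operatorname{Hom}(X',H)=0$ by 5.2.2 (i). Hence $u=0$. $\square$

## 5.4. The formula in each degree

*Proof of the theorem of the introduction.* By 5.3.1 and 5.3.2, there is a spectral sequence of $G(\mathbb A_f)\times\operatorname{Gal}(\overline F/F)$-modules with first page $(\mathcal H,d)$, converging to $H^*(Sh,V)$. By 4.1.1 (iii), it degenerates at the second page. $\square$

**Corollary 5.4.1.** *Let $h$ be a Hecke operator and let $\sigma\in\operatorname{Gal}(\overline F/F)$, for example a power of a Frobenius element at any prime. Then, for every $i$,*
$$\operatorname{Tr}\big(h\times\sigma,\,H^i(Sh,V)\big)=\operatorname{Tr}(h\times\sigma,\mathcal H^i)-\operatorname{Tr}(h\times\sigma,d\mathcal H^{i-1})-\operatorname{Tr}(h\times\sigma,d\mathcal H^{i}).$$

**Corollary 5.4.2.** *The kernel of $IH^i(Sh^*,V)\to H^i(Sh,V)$ is $d\mathcal H_1^{i-1}$. It is thus a Galois-equivariant quotient of the terms attached to the maximal parabolic subgroups.*

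**Corollary 5.4.3.** *The Galois representation $H^i(Sh,V)$ is a successive extension of at most $q+1$ direct sums of pure representations.*

Indeed, each $\mathcal H_k^i$ is a direct sum of pure representations, and so is each of its subquotients.
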